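\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\inter}{int}

\title[Localization and facets for convex height models]{On localization, facets and the step free energy for two-dimensional height functions with convex interaction}
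\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For integer-valued height functions on $\Z^2$ with an arbitrary even convex interaction, we prove that the zero-slope state is localized if and only if the surface tension has a cusp. In that case correlations decay exponentially; otherwise the variance grows at least logarithmically, with a universal constant. At every temperature the one-sided derivative of the surface tension equals the step free energy, and it is a continuous function of the interaction. The proofs do not use the FKG inequality for the absolute value of the height. They cover in particular the $|\nabla\phi|^p$ models with $p>2$ and integer Lipschitz functions.
\end{abstract}

\maketitle

\section{Introduction}

We call \emph{potential} an even convex function $V:\Z\to[0,\infty]$ with $V(0)=0$, $V(1)<\infty$ and $V(k)\to\infty$ as $k\to\infty$. The associated model gives to a height function $\phi:\Z^2\to\Z$ the formal weight
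\[
\prod_{xy}w\big(\phi(y)-\phi(x)\big),\qquad w=e^{-V},
\]
where the product runs over the edges. The temperature is included in $V$. The standard examples are $V(k)=\beta|k|^p$ with $p\ge1$, and the uniform $M$-Lipschitz functions, for which $w=\one_{[-M,M]}$.

For $\|u\|_\infty<1$, let $Z^u_n$ be the partition function in $\{0,\dots,n\}^2$ with boundary values $\lfloor u\cdot x\rfloor$. By the work of Sheffield \cite{Sh}, the surface tension $\sigma(u)=-\lim_n n^{-2}\log Z_n^u$ exists and is strictly convex, and there is a unique ergodic gradient Gibbs measure $\mu$ of slope zero and minimal free energy. Set
\[
D(x)=\mu\big[(\phi(x)-\phi(0))^2\big],\qquad
\cW=\{p\in\R^2:\ \sigma(u)\ge\sigma(0)+p\cdot u\ \text{ for all }u\}.
\]
The model is \emph{localized} if $D$ is bounded. The set $\cW$ is the flat part, or \emph{facet}, of the equilibrium crystal. It is convex and has the symmetries of the square, so either $\cW=\{0\}$ or $0\in\inter\cW$. A third way of detecting a flat phase is to measure the cost of a step.

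\begin{definition}\label{def:tau}
Let $\T_L$ be the quotient of $\Z^2$ by the translations $(L,L)$ and $(L,-L)$. Let $G_L(x)$ be the ratio between the partition functions on $\T_L$ with and without two opposite unit vortices (screw dislocations) at relative position $x\in\Z^2$; see Section \ref{sec:vort}. Fix a subsequence along which $G_L$ converges pointwise, and call $G$ the limit. The step free energy is
\[
\tau(x)=-\lim_{n\to\infty}\frac1n\log G(nx).
\]
\end{definition}

We check in Section \ref{sec:lor} that $\tau$ is well defined and extends to a seminorm on $\R^2$. Our results say that the three descriptions of the flat phase agree for every potential.

\begin{theorem}\label{th:main}
There is a universal constant $c_0>0$ such that every potential satisfies exactly one of the following.
\begin{itemize}
\item[(L)] The set $\cW$ has non-empty interior, $\mu$ is the law of the gradient of a translation invariant Gibbs measure $\nu$, and for some $C,m>0$
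\[
0\le\Cov_\nu(\phi(x),\phi(y))\le Ce^{-m|x-y|},\qquad x,y\in\Z^2 .
\]
\item[(D)] One has $\cW=\{0\}$ and $\liminf_{|x|\to\infty}D(x)/\log|x|\ge c_0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th:step}
For every potential and every $x\in\R^2$,
\begin{equation}\label{eq:step}
\tau(x)=\lim_{\rho\downarrow0}\frac{\sigma(\rho x)-\sigma(0)}{\rho}.
\end{equation}
Moreover $\tau(x)$ is continuous in the potential, for the pointwise convergence of $w$.
\end{theorem}

Thus $\tau$ does not depend on the subsequence, and the facet is its Wulff shape. The localized potentials form an open set, and the facet shrinks to a point as one approaches the boundary of this set.

\smallskip

Here is the outline of the proof. The step emitted by a vortex has to leave any box around it. We show that the initial piece of this step can be handed over to an independent copy of the surface (Theorem \ref{th:ex}). This gives a finite-size criterion, which holds exactly when there is a facet. When the criterion fails, $G$ is at least of order $1/r$ at distance $r$ along the diagonal.

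The main obstacle is that such a bound suggests only a polynomially small probability for a closed step of size $r$, while delocalization requires fluctuations of order one on many scales. We get around it by a second moment argument. A pair of vortices forces a height difference of order one. By reflection positivity, this response is bounded by the height fluctuations in the absence of vortices, times the square root of a four-vortex correlation. After averaging over the positions of the vortices, a Wick-type inequality shows that the polynomial factors on the two sides cancel.

\subsection{Discussion}
The existence of a delocalized phase for the discrete Gaussian and SOS models is due to Fr\"ohlich and Spencer \cite{FS}. For dimers, the equivalence between localization, exponential decay and facets follows from the exact solution \cite{KOS}.

The work closest to Theorem \ref{th:main} is that of Lammers \cite{L1}. With zero boundary conditions, he proved exponential decay in the localized phase, a universal logarithmic lower bound in the delocalized phase, and openness of the localized phase. His theorem concerns the potentials whose second difference is non-increasing on $\{0,1,\dots\}$, and their convolutions. The restriction comes from the FKG inequality for $|\phi|$ \cite{LO}, and it excludes all potentials of superquadratic growth. Theorem \ref{th:main} removes it, by a different method.

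If $w$ is the sequence of Fourier coefficients of a non-negative function, then $G$ is the two-point function of a plane rotator model. Our theorems show that this function decays exponentially if and only if the height function is localized. For the XY and Villain models this is known from \cite{AHPS,vEL,L2}.

Concerning \eqref{eq:step}, Bricmont, El Mellouki and Fr\"ohlich \cite{BEF} showed that the step free energy is at most the derivative of the surface tension. Miracle-Sol\'e \cite{MS} proved equality for the Ising interface at low temperature. In these works the step is created by the boundary condition, rather than by vortices. Durand and Lammers \cite{DL} relate the mass to the surface tension in the setting of the BKT transition. It is conjectured in \cite{L1} that the decay rate of the height covariance is continuous in the potential. Theorem \ref{th:step} is the corresponding statement for $\tau$; we do not identify the two rates here. We also do not claim that the transition is unique along a family $\beta V$.

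\section{Vortices, correlation inequalities, etc.}\label{sec:tools}
In this section we introduce partition functions with vortices, and we collect the inequalities that follow from convexity and from reflection symmetry.

\subsection{Basic definitions}\label{sec:vort}
Let $\Gamma$ be a finite graph without loops or bridges, cellularly embedded in the sphere or in the torus. A configuration $\eta$ is an antisymmetric integer function on the oriented edges, and its weight is $w(\eta)=\prod_ew(\eta_e)$. For a face $a$, let $\curl\eta(a)$ be the counterclockwise sum of $\eta$ around $a$. Where the curl vanishes, $\eta$ is locally the gradient of a height function. For an integer function $s$ on the faces, define
\[
Z(s)=\sum_{\eta:\ \curl\eta=s}w(\eta),\qquad
G_\Gamma(s)=\frac{Z(s)}{Z(0)},\qquad
G_\Gamma(a,b)=G_\Gamma(\one_a-\one_b).
\]
We write $\bbP_\Gamma$ for the probability proportional to $w(\eta)$ on $\{\curl\eta=0\}$, and $\bbE_\Gamma$ for its expectation. On a torus the periods of $\eta$ are not constrained. Faces of $\Z^2$ are identified with their centers, and $G_L(x)=G_{\T_L}(a,a+x)$.

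On a torus we also use the weights \emph{tilted} by $p\in\R^2$: an edge oriented along the $i$-th unit vector then has weight $w(k)e^{p_ik}$. The tilt is indicated by a superscript $p$. Finally, $Z_n^{\rm free}$ is the partition function of the gradients in a box of $n\times n$ sites with free boundary.

\begin{lemma}\label{lem:sh}
One has $-n^{-2}\log Z^{\rm free}_n\to\sigma(0)$. If $p=0$ or $p\in\inter\cW$, then the measures $\bbP^p$ on $\T_L$ and on $(\Z/2L\Z)^2$ converge locally to $\mu$.
\end{lemma}

\begin{proof}
Let $f(\pi)$ be the specific free energy (energy minus entropy per site) of a translation invariant gradient measure $\pi$. We use the following facts from \cite{Sh}.
\begin{itemize}
\item $f(\pi)$ is the average of $f$ over the ergodic components of $\pi$, and the minimum of $f$ at slope $u$ is a convex function of $u\in\R^2$ (Chapters 2--4).
\item This function extends $\sigma$, and its minimum is the free energy with free boundary (Chapters 6 and 7).
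\item It is strictly convex near $0$, and $\mu$ is the only ergodic minimizer at slope zero (Chapters 8 and 9).
\end{itemize}
Only the convergence remains to be shown. The tilted weights are summable, because $V(k)\ge\sigma((k,0))$. Cover the torus, up to a fraction $O(1/n)$ of its edges, by disjoint boxes of side $n$. By subadditivity of the entropy, $-\log Z^p(0)$ is at least the sum of the tilted free energies of the marginals on the boxes and on the remaining edges. Each of these terms is bounded below. Imposing zero boundary values on large boxes shows that $-\log Z^p(0)$ is at most $\sigma(0)+o(1)$ per site.

It follows that the measures are tight. By lower semicontinuity, a limit point $\pi$ of slope $u$ satisfies $f(\pi)-p\cdot u\le\sigma(0)$. Since $\sigma(u')-p\cdot u'>\sigma(0)$ for all $u'\ne0$, almost every ergodic component of $\pi$ equals $\mu$.
\end{proof}

\subsection{Consequences of convexity}\label{sec:lor}
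Log-concave sequences are always assumed to be non-negative and without internal zeros.

\begin{lemma}\label{lem:lor}
Give each edge of $\Gamma$ a summable log-concave weight, not necessarily even, with $Z(0)>0$. For any $s$, the matrix $M_{ab}=Z(s+\one_a+\one_b)$ has at most one positive eigenvalue. Moreover, for any faces, distinct or not,
\begin{gather}
k\mapsto Z\big(s+k(\one_a-\one_b)\big)\ \text{ is log-concave},\label{eq:lc}\\
G_\Gamma(\one_a+\one_{a'}-\one_b-\one_{b'})\le 2G_\Gamma(a,b)G_\Gamma(a',b')+2G_\Gamma(a,b')G_\Gamma(a',b),\label{eq:wick}\\
G_\Gamma(a,b)\,G_\Gamma(b,c)\le4\,G_\Gamma(a,c).\label{eq:tri}
\end{gather}
\end{lemma}

\begin{proof}
As in \cite{BLP}, call a homogeneous polynomial $\sum c_\alpha z^\alpha$ denormalized Lorentzian if $\sum c_\alpha z^\alpha/\alpha!$ is Lorentzian in the sense of Br\"and\'en and Huh \cite{BH}. We need three properties of this class. It contains the bivariate forms with log-concave coefficients. It is closed under products \cite[Corollary 3.8]{BH}. Its members have M-convex support, and each matrix $(c_{\alpha+\one_a+\one_b})_{a,b}$ has at most one positive eigenvalue.

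To an oriented edge $e$ with weight $w_e$, left face $c$ and right face $c'$, associate the form $\sum_{|k|\le N}w_e(k)z_c^{N+k}z_{c'}^{N-k}$. In the product of these forms, the coefficient of $\prod_cz_c^{N\deg c+s(c)}$ increases to $Z(s)$ as $N\to\infty$. This proves the first claim. The $2\times2$ principal minors, together with M-convexity, give \eqref{eq:lc}.

The property of having at most one positive eigenvalue survives if we pass to a principal submatrix, repeat an index, or replace diagonal entries by zero. Take four indices and set the diagonal to zero. The determinant is then non-positive, and it equals $P^2+Q^2+R^2-2(PQ+QR+RP)$, where $P=M_{12}M_{34}$, $Q=M_{13}M_{24}$ and $R=M_{14}M_{23}$. Hence
\[
\sqrt P\le\sqrt Q+\sqrt R,
\]
a known property of Lorentzian polynomials \cite{BHKL}. The choice $s=-\one_b-\one_{b'}$ with indices $(a,a',b,b')$ gives \eqref{eq:wick}. The choice $s=-\one_b-\one_c$ with indices $(a,c,b,b)$ gives \eqref{eq:tri}.
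\end{proof}

For even weights, \eqref{eq:lc} gives $G_\Gamma(a,b)=G_\Gamma(b,a)\le1$. For tilted weights we iterate \eqref{eq:tri} along the faces $a+j(b-a)$, $j=0,\dots,2L$, which close up on $\T_L$. By translation invariance, and then by \eqref{eq:lc},
\begin{equation}\label{eq:tiltbd}
G^p_{\T_L}(a,b)\le4,\qquad G^p_{\T_L}(2\cdot\one_a-2\cdot\one_b)\le16 .
\end{equation}

\begin{lemma}\label{lem:tail}
Let all edges have weight $w$, and let $e$ be an edge between the faces $c$ and $c'$.
\begin{itemize}
\item[(i)] $\bbP_\Gamma(\eta_e=k)\le w(k)$, and $G_\Gamma(c,c')\ge w(1)/\sum_kw(k)$.
\item[(ii)] There is $K=K(V)$ such that, for every $\Gamma$ and every face $b$, the mean of $|\eta_e|$ under the probability proportional to $w(\eta)$ on $\{\curl\eta=\one_c-\one_b\}$ is at most $K$. One may use the same $K$ along a convergent sequence of potentials and for its limit.
\end{itemize}
\end{lemma}

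\begin{proof}
Orient $e$ with $c$ on its left, and put $\Delta=\one_c-\one_{c'}$. Let $Z'$ be the partition function in which the weight of $e$ is replaced by $\one_{\{0\}}$. The configurations with $\curl\eta=s$ and $\eta_e=k$ have total weight $w(k)Z'(s-k\Delta)$. The sequence $\beta_j=Z'(j\Delta)$ is even and log-concave, so it is maximal at $0$. This gives (i).

In (ii) the law of $\eta_e$ is proportional to $w(k)\gamma_k$, where $\gamma_k=Z'(\one_b-\one_c+k\Delta)$. Suppose first that $w>0$, so that all $\beta_j$ and $\gamma_k$ are positive. Apply Lemma \ref{lem:lor} with $s=j\Delta-2\cdot\one_{c'}$ and indices $(b,c',c)$, and set the first diagonal entry to zero. We get
\[
\det\begin{pmatrix}0&\gamma_{j+1}&\gamma_{j+2}\\ \gamma_{j+1}&\beta_j&\beta_{j+1}\\ \gamma_{j+2}&\beta_{j+1}&\beta_{j+2}\end{pmatrix}\ge0,
\quad\text{that is,}\quad
\Big(\frac{\gamma_{j+2}}{\gamma_{j+1}}-\rho_j\Big)^2\le\rho_j(\rho_j-\rho_{j+1}),
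\]
where $\rho_j=\beta_{j+1}/\beta_j$. Since $1\ge\rho_0\ge\rho_1\ge\dots>0$, for each $N$ there is $0\le j<N$ with $\rho_j-\rho_{j+1}\le1/N$. By log-concavity, $\gamma_{k+1}\le(1+N^{-1/2})\gamma_k$ for all $k\ge N$. Exchanging $c$ and $c'$ gives $\gamma_{-k}\le(1+N^{-1/2})\gamma_{1-k}$ for $k\ge N$.

Choose $N$ and $\lambda<1$ such that $(1+N^{-1/2})w(k+1)\le\lambda w(k)$ for $k\ge N$. The law of $\eta_e$ then decays geometrically outside $[-N,N]$, and $K$ depends only on $N$ and $\lambda$. By convexity, these can be chosen uniformly along a convergent sequence. If $w$ has finite support, approximate it by positive log-concave weights, keeping $\Gamma$ fixed.
\end{proof}

By \eqref{eq:tri} and Lemma \ref{lem:tail}(i), the function $-\log(G/4)$ is finite, positive and subadditive on $\Z^2$. Therefore $\tau$ exists, it extends to a seminorm with the symmetries of the square, and
\begin{equation}\label{eq:Gtau}
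G(x)\le4e^{-\tau(x)}.
\end{equation}
Lemma \ref{lem:tail}(i) also shows that, for $p=0$, the moments of the gradients converge in Lemma \ref{lem:sh}.

\subsection{Reflections}\label{sec:refl}
We use the diagonal coordinates $[j,t]=j(1,1)+t(-1,1)$. A \emph{row} is a line on which $t$ takes a constant value in $\frac12\Z$. It passes alternately through sites and centers of faces, and it contains no edge. The reflection $\theta$ in a row fixes two rows of $\T_L$, which cut the torus into an upper and a lower half. Set
\[
\langle F\rangle_s=\frac1{Z(0)}\sum_{\curl\eta=s}F(\eta)w(\eta).
\]
Let $F$ depend only on the edges of the upper half, and let $s_1,\dots,s_N$ be supported on faces with center in the closed lower half. Then reflection positivity \cite{FILS} gives
\begin{equation}\label{eq:rp}
\Big(\sum_i\langle F\rangle_{s_i}\Big)^2\le\bbE_{\T_L}[F\,\theta F]\ \sum_{i,l}G_{\T_L}(s_i-\theta s_l).
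\end{equation}
Indeed, cut each face on the two fixed rows by a chord of weight identically $1$, and put its charge in the triangle that belongs to the lower half. Given the values on the chords, the sums over the two halves factorize. Since $\theta$ reverses the sign of the curl, \eqref{eq:rp} is the Cauchy--Schwarz inequality for the sum over these values.

\begin{lemma}\label{lem:mono}
For integers $r\ge0$, let $g(r)=G([r,0])$ and $d(r)=D([r,0])$.
\begin{itemize}
\item[(i)] The function $g$ is non-increasing, and $G([j,t])\le g(\lfloor|j|\vee|t|\rfloor)$.
\item[(ii)] For integers $j,t\ge0$, $D([j,t])$ is non-decreasing in $j$ and in $t$, and
\[
d(j\vee t)\le D([j,t])\le d(j+t).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The Cauchy--Schwarz argument above, with one vortex in each half, gives $G([j,t])^2\le g(r)g(r')$ whenever $r+r'=2|t|$. In particular $g$ is log-convex. Being bounded, it is non-increasing, and (i) follows by symmetry.

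Part (ii) is an inequality of Messager--Miracle-Sol\'e type \cite{MMS}. Let $\theta$ be the reflection in a diagonal or axis-parallel line of sites, and let $0$ and $x$ be on the same side of it. On one of the two tori of Lemma \ref{lem:sh}, $\theta$ fixes two lines. Given the height increments along these lines, the two halves are independent and identically distributed. In each half, $\eta$ is a fixed configuration plus the gradient of a function $h$ that vanishes on the first line and is constant on the second. By convexity, $h$ satisfies the FKG inequality. Therefore
\[
\bbE\big[(\phi(0)-\phi(\theta0))(\phi(x)-\phi(\theta x))\big]=2\,\bbE\big[\Cov(h(0),h(x)\mid\text{lines})\big]\ge0 .
\]
As $L\to\infty$, the left-hand side tends to $D(\theta x)-D(x)$. The diagonal reflections give the monotonicity. For $j\ge t$, the reflection in $\{x_1=j\}$ maps $[j,t]$ to $[j+t,0]$, which gives the upper bound.
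\end{proof}

\section{An exchange inequality}\label{sec:ex}
A \emph{domain} $B$ is a finite connected plane graph whose outer boundary $\partial B$ is a simple cycle, oriented counterclockwise. Let $\zeta$ be an integer function on the edges of $\partial B$. We write $Z_B(\zeta)$ for the total weight of the configurations on $B$ that equal $\zeta$ on $\partial B$ and have zero curl on the inner faces. For an inner face $a$, we define $Z_B^a(\zeta)$ in the same way, with $\curl\eta=\one_a$. In both cases the weights of the edges of $\partial B$ are included.

\begin{theorem}\label{th:ex}
For every domain $B$, every inner face $a$ and all $\zeta,\zeta'$,
\[
Z^a_B(\zeta')\,Z_B(\zeta)\le\sum_{e\in\partial B}(\zeta'_e-\zeta_e)^+\,Z_B(\zeta'-\one_e)\,Z^a_B(\zeta+\one_e).
\]
\end{theorem}

This yields an inequality of the type introduced by Simon and Lieb for ferromagnets \cite{Si,Li}, in which one is free to choose the boundary condition $\zeta$. When $Z_B(\zeta)>0$, set
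\[
G_B^\zeta(e)=\frac{Z^a_B(\zeta+\one_e)}{Z_B(\zeta)},\qquad J_B^\zeta(e)=(K+1+|\zeta_e|)\,G_B^\zeta(e).
\]

\begin{corollary}\label{cor:simon}
Let $\Gamma$ contain $B$ together with its inner faces, and let $c_e$ be the face outside $B$ adjacent to $e\in\partial B$. For every face $b$ outside $B$ and every $\zeta$ with $Z_B(\zeta)>0$,
\begin{equation}\label{eq:simon}
G_\Gamma(a,b)\le\sum_{e\in\partial B}J_B^\zeta(e)\,G_\Gamma(c_e,b).
\end{equation}
If instead $\zeta$ is the restriction to $\partial B$ of a sample of $\bbP_\Gamma$, then
\begin{equation}\label{eq:ann}
\bbE_\Gamma\big[G_B^\zeta(e)\big]\le G_\Gamma(a,c_e),\qquad
\bbE_\Gamma\big[J_B^\zeta(e)\big]\le(2K+2)\,G_\Gamma(a,c_e).
\end{equation}
\end{corollary}

\begin{proof}
Decompose $Z(\one_a-\one_b)$ according to the configuration outside $B$ and the values $\zeta'$ on $\partial B$, and apply Theorem \ref{th:ex}. The $e$-th term is a sum over configurations with curl $\one_{c_e}-\one_b$, each counted with a factor at most $|\eta_e|+1+|\zeta_e|$. Lemma \ref{lem:tail}(ii) gives \eqref{eq:simon}.

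Similarly, $Z(0)\bbE_\Gamma[G^\zeta_B(e)]$ is the total weight of a set of configurations with curl $\one_a-\one_{c_e}$, for which $\eta_e=\zeta_e+1$. This and Lemma \ref{lem:tail}(ii) give \eqref{eq:ann}.
\end{proof}

To prove Theorem \ref{th:ex} we use the cluster reflections of \cite[Chapter 8]{Sh} and \cite{CP}, performed at many levels at once. Call a set $I\subset\Z$ \emph{centered} if, together with $k$, it contains every $k'$ of the same parity with $|k'|\le|k|$. Consider a locally finite graph with a centered set $I_e$ on each edge, and with disjoint sets of vertices $A_k$, $k\in\Z$.

An integer function $\psi$ is \emph{admissible} if $\psi(x)-\psi(y)\in I_{xy}$ for all edges. It is \emph{terraced} if in addition the vertices can be partitioned into sets $R_k\supset A_k$ such that
\begin{equation}\label{eq:terr}
\psi(x)\ge k\ \text{ and }\ \psi(y)\le j\qquad\text{for every edge $xy$ with $x\in R_k$, $y\in R_j$, $j<k$.}
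\end{equation}
An edge $xy$ is \emph{$k$-locked} if $2k-\psi(x)-\psi(y)\notin I_{xy}$, that is, if it is forbidden to reflect only one of its endpoints about the level $k$. Let $C_k(\psi)$ be the set of vertices joined to $A_k$ by a path, possibly empty, of $k$-locked edges.

\begin{lemma}\label{lem:terr}
If $\psi$ is terraced, then the sets $C_k(\psi)$ are disjoint. The function $\chi$ equal to $2k-\psi$ on each $C_k(\psi)$, and to $\psi$ elsewhere, is admissible. The map $\psi\mapsto\chi$ is injective on terraced functions.
\end{lemma}

\begin{proof}
If $\psi(x)\ge k\ge\psi(y)$, then $|2k-\psi(x)-\psi(y)|\le\psi(x)-\psi(y)$, so the edge $xy$ is not $k$-locked. By \eqref{eq:terr}, no edge leaving $R_k$ is $k$-locked. Hence $C_k:=C_k(\psi)\subset R_k$.

The function $\chi$ is clearly admissible on edges with both ends in the same $C_k$, or in none of them. It is admissible on an edge from $C_k$ to an unreflected vertex, because such an edge is not $k$-locked. If $x\in C_k$ and $y\in C_j$ with $j<k$, then $\ell=\psi(x)-\psi(y)\ge k-j$, and $|\chi(x)-\chi(y)|=|2(k-j)-\ell|\le\ell$. Thus $\chi$ is admissible.

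For injectivity it is enough to show that $C_k(\chi)=C_k$. An edge inside $C_k$ is $k$-locked for $\chi$ if and only if it is $k$-locked for $\psi$. Let $xy$ be an edge with $x\in C_k$ and $y\notin C_k$. Then $2k-\chi(x)-\chi(y)=\psi(x)-\chi(y)$. If $y$ is not reflected, this number lies in $I_{xy}$ because $\psi$ is admissible. If $y\in C_j$, it equals $\psi(x)+\psi(y)-2j$, which lies in $I_{xy}$ because the edge is not $j$-locked for $\psi$. So no edge leaving $C_k$ is $k$-locked for $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
Both sides are sums over pairs $(\eta',\eta)$, and we compare them for a fixed value of $\omega=\eta'+\eta$. The difference $\delta=\eta'-\eta$ has edge weights
\[
w_e(k)=w\big(\tfrac{\omega_e+k}2\big)\,w\big(\tfrac{\omega_e-k}2\big)\,\one\{k\equiv\omega_e\bmod2\}.
\]
Since $w$ is log-concave, the sets $\{k:w_e(k)>v\}$ are centered. Writing $w_e(k)=\int_0^\infty\one\{w_e(k)>v\}\,dv$, we may replace each $w_e$ by the indicator of a centered set $I_e$.

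Put $\xi=\zeta'-\zeta$. Let $\mathcal X$ be the set of allowed $\delta$ with curl $\one_a$ and boundary values $\xi$. Let $\mathcal X_e$ be the set of allowed $\delta$ with curl $-\one_a$ and boundary values $\xi-2\cdot\one_e$. We have to show that
\begin{equation}\label{eq:count}
|\mathcal X|\le\sum_{e\in\partial B}\xi_e^+\,|\mathcal X_e|.
\end{equation}

Let $\tilde B$ be the infinite cyclic cover of $B$ around the face $a$, and let $T$ be the deck transformation for one counterclockwise turn. It is a planar graph drawn in a strip. One side of the strip is the lift $(y_i)_{i\in\Z}$ of $\partial B$, with $Ty_i=y_{i+N}$. Each $\delta\in\mathcal X$ lifts to the gradient of a function $\psi$ with $\psi(y_0)=0$ and $\psi\circ T=\psi+1$. The values $\psi(y_i)$ depend only on $\xi$.

Let $P$ be the component of $\{\psi\ge1\}$ that contains the positive end of the strip. Let $Q$ be the component of the complement of $P$ that contains the negative end, and let $U$ be the complement of $Q$. An edge from $U$ to $Q$ starts in $P$, so it has $\psi\ge1$ at its first end and $\psi\le0$ at the other. Since $TP\subset P$, we have $TU\subset U$. Both $U$ and $Q$ are connected, so by planarity there is an $i$ such that $y_l\in U$ exactly when $l>i$. In particular
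\begin{equation}\label{eq:exit}
\psi(y_i)\le0<\psi(y_{i+1}).
\end{equation}
For a given $e\in\partial B$, exactly $\xi_e^+$ of its lifts $y_iy_{i+1}$ satisfy \eqref{eq:exit}. To prove \eqref{eq:count} it is therefore enough to inject the set of $\delta$ with a given index $i$ into the corresponding $\mathcal X_e$.

Put $A_k=\{y_l:\ i+(k-1)N<l\le i+kN\}$ and $R_k=T^{k-1}U\setminus T^kU$. An edge leaving $T^kU$ has $\psi\ge k+1$ at its inner end and $\psi\le k$ at its outer end. Hence \eqref{eq:terr} holds, and Lemma \ref{lem:terr} applies. We have $C_{k+1}(\psi)=TC_k(\psi)$, so that $\chi\circ T=\chi+1$. The gradient of $-\chi$ therefore projects to an allowed configuration on $B$ with curl $-\one_a$. Since $-\chi=\psi-2k$ on $A_k$, its boundary values are $\xi-2\cdot\one_e$. The values of $\chi$ on the $y_l$ are determined by $i$ and $\xi$, so this configuration determines $\chi$, and hence $\psi$.
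\end{proof}

\section{The faceted phase}\label{sec:facet}
Let $B_n$ be the square of $(2n+1)\times(2n+1)$ faces centered at $a$, and write $z_e=c_e-a$ for $e\in\partial B_n$. Let $\cQ$ be the set of $q\in\R^2$ such that
\begin{equation}\label{eq:crit}
\sum_{e\in\partial B_n}J^\zeta_{B_n}(e)\,\exp|q\cdot z_e|<1\qquad\text{for some $n$ and some $\zeta$.}
\end{equation}
This set is open. Let also $\cK=\{q:\ q\cdot x\le\tau(x)\text{ for all }x\}$.

\begin{proposition}\label{prop:Q}
One has $\cQ=\inter\cW=\inter\cK$.
\end{proposition}

Before proving the proposition, we derive Theorem \ref{th:step} from it.

\begin{proof}[Proof of Theorem \ref{th:step}]
Each of the sets $\cW$ and $\cK$ is either $\{0\}$ or the closure of its interior. Hence $\cW=\cK$, and \eqref{eq:step} is the equality of their support functions.

Let $w_j\to w$ pointwise, and fix a common constant $K$. The partition functions in a fixed box converge, by dominated convergence. So a point that satisfies \eqref{eq:crit} for $w$ satisfies it for $w_j$ when $j$ is large. This gives $\liminf_j\tau_j(x)\ge\tau(x)$.

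For the other direction, tile a large box by boxes of side $n$. Since $w\le1$, we get
\[
\sigma(u)\le-n^{-2}\log Z^u_n\quad\text{if }nu\in\Z^2,\qquad
\sigma(0)\ge-n^{-2}\log\Big(Z_n^{\rm free}\sum_kw(k)\Big).
\]
Apply these bounds to $w_j$, and let $j\to\infty$ and then $n\to\infty$. This gives $\limsup_j(\sigma_j(u)-\sigma_j(0))\le\sigma(u)-\sigma(0)$ for small rational $u$. By convexity the limit in \eqref{eq:step} is an infimum. Hence $\limsup_j\tau_j(x)\le\tau(x)$ for rational $x$, and then for all $x$, because the $\tau_j$ are seminorms.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Q}}
\emph{The interiors are contained in $\cQ$.} Let $\mathcal S$ be $\cK$ or $\cW$. We claim that, for $p\in\inter\mathcal S$,
\begin{equation}\label{eq:loc}
\mu\big[G^\zeta_{B_n}(e)\big]\le4\exp(-p\cdot z_e).
\end{equation}
For $\cK$ this follows from \eqref{eq:ann}, Lemma \ref{lem:sh}, Fatou's lemma and \eqref{eq:Gtau}.

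For $\cW$ we use the tilted torus. Two configurations counted in $Z_{B_n}^a(\zeta+\one_e)$ and in $Z_{B_n}(\zeta)$ differ by a finitely supported configuration with curl $\one_a-\one_{c_e}$. The ratio of their tilt factors is therefore $\exp(p\cdot z_e^\perp)$, where $\perp$ is the rotation by $\pi/2$. As in \eqref{eq:ann}, and by \eqref{eq:tiltbd},
\[
\exp(p\cdot z_e^\perp)\ \bbE^p_{\T_L}\big[G^\zeta_{B_n}(e)\big]\le G^p_{\T_L}(a,c_e)\le4 .
\]
Lemma \ref{lem:sh}, Fatou's lemma and the invariance of $\cW$ under this rotation give \eqref{eq:loc}.

Now let $q\in\inter\mathcal S$. Choosing $p$ close to $\pm q$, we can bound the right-hand side of \eqref{eq:loc} by $4\exp(-|q\cdot z_e|-\varepsilon n)$, with $\varepsilon>0$ independent of $n$ and $e$. By Lemma \ref{lem:tail}(i), $\max_e|\zeta_e|\le n$ with probability tending to one. Markov's inequality shows that \eqref{eq:crit} holds for large $n$ and some $\zeta$.

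\smallskip
\emph{$\cQ$ is contained in $\cK$.} Fix $q$, $n$ and $\zeta$ as in \eqref{eq:crit}. Inequality \eqref{eq:simon} passes to the limit $G$. We iterate it with translates of $B_n$, stopping when the current box contains $b$. Since $G\le1$ and $\sum_eJ^\zeta_{B_n}(e)<1$, the remainder tends to zero. So $G(b-a)$ is at most the sum of $\prod_iJ_{B_n}^\zeta(e_i)$ over the stopped sequences $(e_i)$. No such sequence is an initial segment of another, so \eqref{eq:crit} gives
\begin{equation}\label{eq:walk}
\sum_{(e_i)}\ \prod_iJ^\zeta_{B_n}(e_i)\,\exp\Big|q\cdot\sum_iz_{e_i}\Big|\le1 .
\end{equation}
Therefore $G(x)\le C\exp(-|q\cdot x|)$, and $q\in\cK$.

\smallskip
\emph{$\cQ$ is contained in $\cW$.} Since $\cQ$ is open and $\cW$ is closed, we may assume that $q\in\cQ$ is orthogonal to some $v\in\Z^2\setminus\{0\}$. Let $\gamma$ be a bi-infinite lattice path, monotone in both coordinates and invariant under translation by $v$. Let $\Gamma$ be the part of the cylinder $\Z^2/Lv\Z$ between $\gamma-Lv^\perp$ and $\gamma+Lv^\perp$. It has area $2L^2|v|^2$, and we embed it in the sphere with two end faces $b_-$ and $b_+$.

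Start from a face $c$ adjacent to $\gamma$, and iterate \eqref{eq:simon} until the box no longer fits in the cylinder. By \eqref{eq:walk}, $G_\Gamma(c,b_\pm)\le C\exp(-|q||v|L)$. Next apply \eqref{eq:simon} and \eqref{eq:ann} to the domain bounded by $\gamma$ that has $b_-$ as an inner face. This gives
\[
G_\Gamma(b_-,b_+)\le(2K+2)\sum_{e\in\gamma}G_\Gamma(b_-,c_e)\,G_\Gamma(c_e,b_+)\le CL\exp(-2|q||v|L).
\]
We now bound the weight of many steps by the product of their individual weights, as is done for staircase boundary conditions in \cite[Appendix 1]{BEF} and \cite[Theorem 4.1]{CMT}. Here the bound is a case of \eqref{eq:lc}:
\begin{equation}\label{eq:many}
Z\big(k(\one_{b_-}-\one_{b_+})\big)\le Z(0)\,G_\Gamma(b_-,b_+)^{|k|}.
\end{equation}
Let $u$ be rational with $\|u\|_\infty<1$, and let $L\to\infty$ with $k=Lu\cdot v\in\Z$. Tile most of $\Gamma$ by large boxes, and fix the gradient of $\lfloor u\cdot x\rfloor$ outside their interiors. This shows that the left-hand side of \eqref{eq:many} is at least $\exp(-2L^2|v|^2(\sigma(u)+o(1)))$. Tiling by boxes with free boundary and using Lemma \ref{lem:sh}, we get $Z(0)\le\exp(-2L^2|v|^2(\sigma(0)-o(1)))$. Hence
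\[
\sigma(u)-\sigma(0)\ge|q|\,|u\cdot v|/|v|=|u\cdot q^\perp| .
\]
By convexity this holds for all $u$. So $q^\perp\in\cW$, and by symmetry $q\in\cW$. \qed

\subsection{Exponential decay}
A \emph{level path} of $\phi$ is a path in the dual lattice such that, for some $k$, every edge it crosses has $\phi>k$ at its right end and $\phi\le k$ at its left end.

\begin{lemma}\label{lem:path}
If $\cW\ne\{0\}$, there are $C,m>0$ such that the $\mu$-probability that a level path starting from a given face reaches distance $n$ is at most $Ce^{-mn}$.
\end{lemma}

\begin{proof}
Take $m>0$ with $p=(0,m)\in\inter\cW$. By passing to a subpath and using the rotations, it is enough to consider a self-avoiding level path that crosses $B=[0,n]\times[-n,n+1]$. We may assume that it goes from a given edge $e$ of the left side to a given edge $e'$ of the right side. By Lemma \ref{lem:tail}(i) we may also assume that $|\eta_e|\le n$. Call this event $E$.

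Work on $\T_L$, and fix the configuration outside $B$ and on $\partial B$. There are at most $n$ possible levels for the path. Fix one of them, and normalize $\phi$ on $B$ so that this level is $k=0$. Let $R_1$ and $R_0$ be the parts of $B$ below and above the path. The sets $A_i=R_i\cap\partial B$ depend only on $e$ and $e'$.

Decompose $w$ into indicators of centered sets, as in Section \ref{sec:ex}, and apply Lemma \ref{lem:terr}. The function $-\chi$ equals $\phi-2$ on $A_1$ and $\phi$ on $A_0$. So the untilted weight of our configurations is at most that of all configurations with these new boundary values. The latter have charges $\pm2$ at the outer faces $c_e$ and $c_{e'}$. Their sum over the upward edges has increased by $2(n+1)$, so their tilt factor is larger by $e^{2m(n+1)}$. Summing over the levels and the exterior configurations, and using \eqref{eq:tiltbd}, we get
\[
\bbP^p_{\T_L}(E)\le16\,n\,e^{-2mn}.
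\]
By Lemma \ref{lem:sh} the same bound holds for $\mu(E)$. It remains to sum over $e$ and $e'$ and to decrease $m$.
\end{proof}

\begin{proposition}\label{prop:L}
If $\cW\ne\{0\}$, then alternative {\rm(L)} of Theorem \ref{th:main} holds.
\end{proposition}

\begin{proof}
A \emph{$k$-contour} is a connected component of the set of dual edges that separate $\{\phi>k\}$ from $\{\phi\le k\}$. Orient these edges as in a level path. Every dual vertex then has equal in- and out-degree. Hence, if the level paths from a vertex reach only a finite set, this set is the whole contour. So all contours are finite almost surely, and Lemma \ref{lem:path} bounds their diameters.

A contour that surrounds a site $x$ crosses the horizontal ray from $x$. If it crosses the $j$-th edge $e_j$ of the ray, then its diameter is at least $j$. The edge $e_j$ is crossed by $|\eta_{e_j}|$ contours. By Lemmas \ref{lem:tail}(i) and \ref{lem:path}, the number $N_x$ of contours surrounding $x$ has finite moments of all orders.

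As for the Ising model, it follows that the sites surrounded by no $k$-contour form an infinite connected set, on which $\one\{\phi>k\}$ takes a constant value $\epsilon_k$. Every connected set on which this indicator takes the other value is surrounded by a single $k$-contour. The sequence $\epsilon_k$ is non-increasing, and it equals $\one\{\phi(0)>k\}$ for all but finitely many $k$.

Fix the additive constant in $\phi$ by requiring that $\epsilon_k=1$ exactly for $k<0$. Then $|\phi(x)|\le N_x$. This normalization commutes with the translations and with $\phi\mapsto-\phi$, and it is not affected by changing finitely many heights. The law $\nu$ of $\phi$ is therefore a translation invariant Gibbs measure with mean zero.

Given $\phi$, take independent variables $v_e$, uniform on $[0,w(\eta_e))$, and set $I_e=\{k:w(k)>v_e\}$. A $0$-locked edge $xy$ has $\phi(x)\phi(y)>0$. So the cluster of $x$ in the graph of $0$-locked edges is finite, and if it contains $y\ne x$ then some contour surrounds both $x$ and $y$. By the Gibbs property, changing the sign of $\phi$ on this cluster preserves the joint law of $\phi$ and $(v_e)$. Hence only the event that $y$ belongs to the cluster of $x$ contributes to $\nu[\phi(x)\phi(y)]$, and for $x\ne y$
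\[
0\le\nu[\phi(x)\phi(y)]\le\nu[N_0^4]^{1/2}\ \nu(\text{a contour surrounds $x$ and $y$})^{1/2}.
\]
Summing over the edges of the ray from $x$, we see that the last probability is exponentially small in $|x-y|$.
\end{proof}

\section{Lower bound on the variance}\label{sec:lb}
To complete the proof of Theorem \ref{th:main}, we assume that $\cW=\{0\}$ and prove (D). In this section $C$ denotes universal constants.

By Proposition \ref{prop:Q}, the set $\cQ$ is empty. Hence $\sum_eJ^\zeta_{B_n}(e)\ge1$ for all $n$ and $\zeta$. Averaging with \eqref{eq:ann} gives $(2K+2)\sum_eG(z_e)\ge1$. By Lemma \ref{lem:mono}(i), there is $c_V>0$ such that
\begin{equation}\label{eq:poly}
g(r)\ge c_V/r,\qquad r\ge1 .
\end{equation}
In the spirit of \cite{ADC}, we work on scales where $g$ does not drop too fast. We say that $n=2^k$ is \emph{regular} if
\begin{equation}\label{eq:reg}
g(r)\le\Big(\frac{8n}{r\vee1}\Big)^{5/4}g(4n)\qquad\text{for all }0\le r\le4n .
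\end{equation}

\begin{proposition}\label{prop:unc}
Let $n$ be regular, $\mathcal D_n=\{0,1,2,4,\dots,n\}$ and $\bar t=t\vee1$. Then
\[
1\le C\sum_{t\in\mathcal D_n}\big(\bar t/n\big)^{1/4}\big(d(8n)-d(t)\big).
\]
\end{proposition}

Let us show that this implies (D). Put $M_k=1\vee\max_{0\le i\le k}2^{5i/4}g(2^i)$. Since $g$ is non-increasing, we have $M_0=1$ and $M_{k+1}\le2^{5/4}M_k$, and $2^k$ is regular whenever $M_{k+2}>M_{k+1}$. By \eqref{eq:poly}, $M_k\ge c_V2^{k/4}$. Hence at least $N/5-O(1)$ of the scales $2^k$, $k\le N$, are regular. Only the $O(1)$ term depends on $V$.

Let $\Delta_0=d(1)$, and $\Delta_i=d(2^i)-d(2^{i-1})\ge0$ for $i\ge1$. For a regular scale $2^k$, Proposition \ref{prop:unc} gives
\[
1\le C\sum_{i\le k+3}2^{(i-k)/4}\Delta_i .
\]
Summing over the regular scales with $k\le N$, we get $N/5-O(1)\le C\,d(2^{N+3})$. By Lemma \ref{lem:mono}(ii), this is the bound in (D) for the even sites $x$. It extends to the odd sites by the triangle inequality for $\sqrt D$. Together with Proposition \ref{prop:L}, this proves Theorem \ref{th:main}.

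\subsection{Proof of Proposition \ref{prop:unc}}
On the row $t=0$ consider the two sets of faces
\[
\cA=\{[j+\tfrac12,0]:\ n\le j<2n\},\qquad\cB=\{[j+\tfrac12,0]:\ 3n\le j<4n\}.
\]
For an integer $t\ge0$, consider the sum of $\eta$ along the zigzag path from $[j',t]$ to $[j,t]$ that runs between the rows $t$ and $t+\frac12$. Let $X_t$ be the average of this sum over $0\le j<n$ and $2n\le j'<3n$. In the absence of vortices,
\[
X_t=\sum_jf(j)\,\phi([j,t]),\qquad f=\tfrac1n\big(\one_{[0,n)}-\one_{[2n,3n)}\big).
\]

Suppose that $\curl\eta=\one_a-\one_b$, with $a\in\cA$ and $b\in\cB$. Each path in the definition of $X_0$, followed by its reversed mirror image in the row $0$, is a counterclockwise loop that surrounds $a$ and not $b$. The sum of $\eta$ along this loop is $1$. The reflection in the row $0$, composed with $\eta\mapsto-\eta$, preserves the weights and the vortices, and it exchanges the contributions of the two halves of the loop. Therefore, on $\T_L$,
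\begin{equation}\label{eq:ward}
\langle X_0\rangle_{\one_a-\one_b}=\tfrac12\,G_{\T_L}(a,b).
\end{equation}

Write $X_0=\sum_{t\in\mathcal D_n}Y_t$. Here $Y_n=X_n$, and $Y_t=X_t-X_{t'}$ for $t<n$, where $t'$ is the next element of $\mathcal D_n$. Let $\theta_t$ be the reflection in the row $t/2$. The function $Y_t$ depends on edges above this row, and the vortices lie on it or below it. Sum \eqref{eq:ward} over $a$ and $b$, apply \eqref{eq:rp} to each $Y_t$, and bound the four-vortex correlations by \eqref{eq:wick}. Letting $L\to\infty$, we obtain
\begin{equation}\label{eq:key}
\tfrac12\,S\le\sum_{t\in\mathcal D_n}\mu[Y_t\,\theta_tY_t]^{1/2}\,\big(2S^2+2S_t^2\big)^{1/2},
\end{equation}
where
\[
S=\sum_{a\in\cA,\,b\in\cB}G(b-a),\qquad S_t=\sum_{a,a'\in\cA}G(\theta_ta'-a).
\]
By Lemma \ref{lem:mono}(i) and \eqref{eq:reg},
\begin{equation}\label{eq:S}
n^2g(4n)\le S\le Cn^2g(4n),\qquad
S_t\le n\sum_{|j|<n}g(|j|\vee t)\le Cn^2g(4n)\,(n/\bar t)^{1/4}.
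\end{equation}

We claim that
\begin{equation}\label{eq:Y}
\mu[Y_t\,\theta_tY_t]\le6\,(\bar t/n)\,\big(d(6n)-d(t)\big).
\end{equation}
Since $\sum_jf(j)=0$, we have
\[
\kappa(t):=\mu[X_0X_t]=-\tfrac12\sum_{j,j'}f(j)f(j')\,D([j-j',t]).
\]
For $t=n$, the left-hand side of \eqref{eq:Y} is $\kappa(n)$. We may subtract the constant $d(n)$ from $D$ in the last formula. Lemma \ref{lem:mono}(ii) then gives $\kappa(n)\le2(d(4n)-d(n))$.

For $t<n$, the left-hand side of \eqref{eq:Y} is $\kappa(t)-2\kappa(t')+\kappa(2t'-t)$, and $2t'-t\le3\bar t$. We use Lemma \ref{lem:mono}(ii) and the bound $\sum_j|f(j)f(j+i)|\le2/n$. They give
\begin{align*}
\mu[Y_t\,\theta_tY_t]&\le\tfrac12\sum_{j,j'}|f(j)f(j')|\,\big(D([j-j',3\bar t\,])-D([j-j',t])\big)\\
&\le\frac2n\sum_{i=0}^{3n}\big(d(i+3\bar t\,)-d(i\vee t)\big).
\end{align*}
The last sum telescopes, and it is at most $3\bar t\,(d(6n)-d(t))$. This proves \eqref{eq:Y}.

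Insert \eqref{eq:S} and \eqref{eq:Y} in \eqref{eq:key}, and divide by $n^2g(4n)>0$. We get
\[
1\le C\sum_{t\in\mathcal D_n}(\bar t/n)^{1/4}\big(d(8n)-d(t)\big)^{1/2}.
\]
Since $\sum_{t\in\mathcal D_n}(\bar t/n)^{1/4}\le C$, the proposition follows from the Cauchy--Schwarz inequality. \qed

\end{document}
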